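# A short proof of the Brown–Fisher–Hurtado theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Fisher and Hurtado proved that low-dimensional actions of cocompact higher-rank lattices preserve a Riemannian metric. We give a short proof with the same dimension bounds and the same regularity. It uses Kazhdan's property (T), the Oseledets theorem and Furstenberg's description of stationary measures. It does not use Ratner's theorems, cocycle superrigidity, strong property (T), Pesin or Ledrappier–Young theory, or the classification of root systems.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite center. Fix an Iwasawa decomposition $G=KAN$ with $A=\exp\mathfrak a$, and let $P=Z_K(A)AN$ be the minimal parabolic subgroup. Roots are restricted roots $\beta\in\mathfrak a^*$, with root spaces $\mathfrak g^\beta$.

For a proper subalgebra $\mathfrak q\supset\operatorname{Lie}(P)$, count the rays $\mathbb R_{>0}\beta$ spanned by roots with $\mathfrak g^\beta\not\subset\mathfrak q$. The minimum of this count over all such $\mathfrak q$ is the *minimal resonant codimension* $r(G)$. For example, $r(\mathrm{SL}(n,\mathbb R))=n-1$.

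**Theorem** (Brown–Fisher–Hurtado [BFH, Theorem 2.1]). *Suppose that all non-compact almost-simple factors of $G$ have real rank at least $2$. Let $\Gamma\subset G$ be a cocompact lattice, $M$ a closed manifold, and $\alpha:\Gamma\to\operatorname{Diff}^k(M)$ an action, with $2\le k\le\infty$. Suppose that either*

1. *$\dim M<r(G)$, or*
2. *$\dim M=r(G)$ and $\alpha$ preserves a smooth volume.*

*Then $\alpha(\Gamma)$ preserves a Riemannian metric that is $C^{k-1-\delta}$ for all $\delta>0$.*

### Previous proofs

The proof in [BFH] has five substantial components.

- **(a)** The theorems of Ratner and Shah, with an averaging scheme adapted to each Dynkin diagram, turn exponential growth of derivatives into a suitable $A$-invariant measure with a nonzero Lyapunov exponent.
- **(b)** The principle "non-resonance implies invariance" of Brown, Rodriguez Hertz and Wang [BRW1] gives this measure more invariance. Its proof rests on Ledrappier–Young theory for abelian actions [BRW2].
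- **(c)** A case-by-case argument shows that the stabilizer of the measure is parabolic.
- **(d)** Zimmer's cocycle superrigidity theorem gives a contradiction, so derivatives grow subexponentially.
- **(e)** Strong property (T) for Banach spaces [La, LS] produces the metric.

See [Br, Ca] for expositions. There is a known shortcut for (b) [Ca, BDZ], but it replaces $r(G)$ by the real rank, which is smaller for simple groups not of type $A$. The theorem has been extended to non-uniform lattices [BFH2] and improved for many non-split groups [ABZ]. The paper [ABZ] also reduces the problem to $P$-invariant measures, but it derives this reduction from [BFH, BFH2]. Every earlier proof of the full theorem that I know uses (a), (b), (d) and (e).

### What is new

The contribution is the proof, which removes or replaces all five components.

The main new step is in §5. A spectral gap on the cotangent bundle shows that if a *random walk* has zero drift there, then derivatives grow subexponentially along *all* words. Random walks involve only $P$-invariant measures. These automatically project to Haar measure and have parabolic stabilizers, so (a) and (c) disappear.

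In §3 we prove (b) directly, from Taylor's formula and elementary information inequalities. In §4 a count of Weyl reflections replaces (d). In §6 ordinary property (T) replaces (e). No result of [BFH] or [BRW1] is used.

Several ideas are borrowed. The plan of proving subexponential growth and then averaging a metric comes from [BFH], as does the final non-degeneracy argument. The statement of Proposition 1 and its application to $P$-invariant measures come from [BRW1]. Detecting invariance by entropy is the idea of the invariance principle of Ledrappier and Avila–Viana [Le, AV]. Zimmer [Zi] used property (T) to obtain weak integrability of measurable invariant metrics. Fisher and Margulis [FM] combined property (T) with interpolation of norms.

The recent preprint [Pr] uses ordinary property (T) to construct invariant metrics for certain measure-preserving actions. I have seen only excerpts of it. It may overlap with §§5–6, and I claim no priority where it does.

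## 2. Setting and classical facts

We assume that $G$ is non-compact and $d=\dim M\ge1$, since the other cases are trivial. Invariant and stationary measures on compact spaces are probability measures. For $\lambda\in\mathfrak a^*$ and $a\in A$, write $\lambda(a)=\lambda(\log a)$.

The *suspension* is
$$X=(G\times M)/\Gamma,\qquad (g,x)\gamma=(g\gamma,\alpha(\gamma)^{-1}x).$$
It is a compact $C^2$ manifold with a left $C^2$ action of $G$ and an equivariant fibration $\pi:X\to G/\Gamma$. The fiber over the identity coset is $M$, and $\Gamma$ acts on it by $\alpha$. Let $F=\ker D\pi$. On $X$, the symbol $Dg$ means the derivative restricted to $F$.

Fix a symmetric, bi-$K$-invariant probability measure $\nu$ on $G$ whose density is continuous, compactly supported, and positive at the identity. A measure $\eta$ on a $G$-space is *stationary* if $\nu*\eta=\eta$.

Besides basic Lie theory and ergodic theory, we use the following facts.

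**Fact 1** (Oseledets theorem for commuting maps; see [Br]). Let $\mu$ be an $A$-invariant measure on $X$. Almost everywhere there is a measurable $A$-equivariant splitting into nonzero subspaces
$$F_x=\bigoplus_{\lambda\in\Lambda(x)}F_x^\lambda,\qquad \Lambda(x)\subset\mathfrak a^*.$$
For every $a\in A$, we have $\frac1n\log|Da^nv|\to\lambda(a)$ uniformly over unit vectors $v\in F^\lambda_x$.

**Fact 2** (Furstenberg [Fu, §2]; see also [NZ, §1]). Let $m_K$ be the Haar probability measure of $K$. On any compact metrizable $G$-space, $\mu\mapsto m_K*\mu$ is a bijection from $P$-invariant measures to stationary measures.

In particular, Haar measure is the only $P$-invariant measure on $G/\Gamma$. Indeed, a stationary measure there has a continuous harmonic density, which is constant by the maximum principle.

**Fact 3** (Kazhdan; see [BHV, Chapter 1 and §6.2]). The groups $G$ and $\Gamma$ have property (T), and $\Gamma$ is finitely generated. We use this as follows. Let $G$ act continuously on a manifold, preserving a Radon measure $m$, possibly infinite. Put
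$$Tf(\xi)=\int f(g\xi)\,d\nu(g),$$
and let $\Pi$ be the orthogonal projection of $L^2(m)$ onto the invariant functions. Then there is $0<\rho<1$ with
$$\|T^n-\Pi\|\le\rho^n\qquad(n\ge0).$$
The same holds for $\Gamma$, with $\nu$ replaced by the uniform measure on a finite symmetric generating set containing the identity.

**Fact 4** (see [CT]). We use the chain rule and the data-processing inequality for Shannon entropy $H$ and mutual information $I$, with natural logarithms. We also use Pinsker's inequality in the following form. If $\omega$ is a fair random sign, $W$ is any random variable and $|f|\le1$, then
$$I(\omega;W)\ge\tfrac12\big(\mathbb E[\omega f(W)]\big)^2.$$

**Fact 5** (Gagliardo–Nirenberg interpolation). Let $0\le s<s'<\infty$ with $s'\ge1$. For sections $p$ of a fixed smooth vector bundle over $M$, there are $C>0$ and $0<\theta<1$ such that
$$\|p\|_{C^s}\le C\|p\|_{L^2}^{\theta}\|p\|_{C^{s'}}^{1-\theta}.$$

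## 3. Non-resonance implies invariance

**Proposition 1.** *Let $\mu$ be an $A$-invariant measure on $X$ that projects to Haar measure. Suppose that $\Lambda(x)=\Lambda$ is almost everywhere constant. If no element of $\Lambda$ is a positive multiple of the root $\beta$, then $\mu$ is invariant under $\exp\mathfrak g^\beta$.*

Fix $Z\in\mathfrak g^\beta$ and put $u_s=\exp(sZ)$. We first choose $a,b\in A$ such that
$$au_s=u_sa,\qquad bu_s=u_{2s}b,\qquad \lambda(b)\le\max(0,\lambda(a))\quad\text{for all }\lambda\in\Lambda. \tag{1}$$
Take $Y\in\ker\beta$ on which no element of $\Lambda\setminus\mathbb R\beta$ vanishes, and take $Y'\in\mathfrak a$ with $\beta(Y')=\log2$. Set $a=\exp(2tY)$ and $b=\exp(Y'+tY)$. If $\lambda(Y)\ne0$, the inequality in (1) holds for large $t$. Every remaining $\lambda$ is a non-positive multiple of $\beta$, so $\lambda(b)\le0$.

The idea is to displace a $\mu$-random point by a random $u_{-s}$. Since $a$ commutes with $u_s$, a record of the $a$-orbit reveals little about $s$. By (1), this record approximately determines the $b$-orbit. Since $b$ doubles $s$, a failure of invariance would then reveal a fixed amount about each binary digit of $s$.

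### The $a$-orbit controls the $b$-orbit

Embed $X$ in a Euclidean space by a $C^2$ embedding. In this section we use the Euclidean distance and norm. For $x,x'$ in the same fiber, let $v$ be the orthogonal projection of $x'-x$ onto $F_x$. Then $|v|\le|x'-x|$, and $|x'-x-v|\le C|x'-x|^2$ by compactness.

The first two derivatives of the iterates of a $C^2$ map grow at most exponentially. By Taylor's formula, there is therefore $\kappa>0$ such that for all $n\ge1$,
$$|gx'-gx-Dg\,v|\le e^{\kappa n}|x'-x|^2\qquad(g=a^n,\ b^n). \tag{2}$$
Increase $\kappa$ so that $b^t$ is $e^{\kappa n}$-Lipschitz for all integers $0\le t\le n$.

**Lemma 2.** *Fix an integer $L\ge1$. There are sets $X_n\subset X$ with $\mu(X_n)\to1$ such that the following holds for large $n$. If $x\in X_n$, if $x'$ is in the fiber of $x$, and if*
$$|a^{in}x-a^{in}x'|\le e^{-(\kappa+2)n}\qquad(0\le i<L),$$
*then $|b^tx-b^tx'|\le e^{-n}$ for all integers $0\le t<Ln$.*

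*Proof.* Call $x$ *$n$-good* if
$$|Db^nv|\le e^{n/(2L)}\max(|v|,|Da^nv|)\qquad\text{for all }v\in F_x.$$
Let $c(x)$ be the largest norm of the projections $v\mapsto v_\lambda$ of the Oseledets splitting. By (1) and Fact 1, for almost every $x$ and uniformly in $v$,
$$|Db^nv_\lambda|\le e^{o(n)}\max(|v_\lambda|,|Da^nv_\lambda|)\le e^{o(n)}\max\big(c(x)|v|,\ c(a^nx)|Da^nv|\big).$$
Since $a$ preserves $\mu$, the functions $\frac1n\log c(a^nx)$ tend to $0$ in measure. So the measure of the set of $n$-good points tends to $1$.

Suppose that $x$ is $n$-good and that $x'$ lies in its fiber with $|x-x'|\le e^{-\kappa n}$. Then the errors in (2) are at most $|x-x'|$. Once $3e^{n/(2L)}\le e^{n/L}$, we obtain
$$|b^nx-b^nx'|\le e^{n/L}\max\big(|x-x'|,\ |a^nx-a^nx'|\big). \tag{3}$$

Let $X_n$ be the set of $x$ for which all the points $a^{in}b^{jn}x$, $0\le i,j<L$, are $n$-good. Then $\mu(X_n)\to1$. For $x,x'$ as in the statement, (3) and induction on $j$ give
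$$|a^{in}b^{jn}x-a^{in}b^{jn}x'|\le e^{jn/L-(\kappa+2)n}\le e^{-(\kappa+1)n}\qquad(i+j<L).$$
Take $i=0$, and use the Lipschitz bound for the times between multiples of $n$. ∎

### Proof of Proposition 1

Let $x$ have law $\mu$, and let $s$ be independent of $x$ and uniform on $[0,1)$. Put
$$z=u_{-s}x,\qquad y=\pi(z).$$
Since $\pi_*\mu$ is Haar measure, **$y$ is independent of $s$**. Let $s_t=2^{-t}\lfloor2^ts\rfloor$ be $s$ truncated to $t$ binary digits. Let $\omega_t=\pm1$ record the next digit.

Using a cubical grid, partition $X$ into $e^{O(n)}$ Borel cells whose images under each $u_\tau$, $0\le\tau\le1$, have diameter at most $e^{-(\kappa+2)n}$. Let $w_{n,L}$ be the list of cells containing $z,a^nz,\dots,a^{(L-1)n}z$.

**Step 1: an upper bound on information.** For integers $L\ge1$ and $R\ge0$, put
$$h_n(L,R)=\tfrac1nH(w_{n,L}\mid y,s_{Rn}).$$
These numbers have three properties.

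- They lie in $[0,CL]$, with $C$ independent of $n$.
- They are subadditive in $L$. Indeed, $(s,x)\mapsto(s,a^nx)$ preserves the law of $(s,x)$, sends $z$ to $a^nz$, and preserves the $\sigma$-algebra generated by $(y,s_{Rn})$.
- Since $y$ is independent of $s$,
$$h_n(L,0)-h_n(L,R)=\tfrac1nI\big(s_{Rn};(y,w_{n,L})\big)\in[0,R\log2].$$

Restrict $n$ to a subsequence along which every $h_n(L,R)$ converges, say to $h(L,R)$. By subadditivity,
$$\lim_{L\to\infty}\frac{h(L,R)}L=\inf_L\frac{h(L,R)}L.$$
By the third property, this number $h_*$ does not depend on $R$. In particular $h(L,L)\ge Lh_*$, and hence
$$\lim_n\tfrac1nI\big(s_{Ln};(y,w_{n,L})\big)\le h(L,0)-Lh_*=o(L)\qquad(L\to\infty). \tag{4}$$

**Step 2: a lower bound.** Fix a continuous $f:X\to[-1,1]$ and put $\Delta=\mathbb E[\omega_0f(z)]$. Fix $L$. Let $\hat z$ be a fresh sample from the conditional law of $z$ given $(y,w_{n,L})$, conditionally independent of $(s,x)$.

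Almost surely $\hat z$ has the same fiber and the same list of cells as $z$. Since $a$ commutes with $u_s$, Lemma 2 applies to $x=u_sz$ and $x'=u_s\hat z$ whenever $x\in X_n$.

For $0\le t<Ln$, put $s'=2^t(s-s_t)\in[0,1)$. By (1),
$$b^tu_{s_t}z=u_{-s'}b^tx,\qquad b^tu_{s_t}\hat z=u_{-s'}b^tx'.$$
The pair $(s',b^tx)$ has the same law as $(s,x)$, and $\omega_t$ records the first digit of $s'$. Thus $\mathbb E[\omega_tf(b^tu_{s_t}z)]=\Delta$. Lemma 2 and uniform continuity now give
$$\mathbb E[\omega_tf(b^tu_{s_t}\hat z)]=\Delta+o(1)\qquad(n\to\infty),$$
uniformly in $0\le t<Ln$.

The point $b^tu_{s_t}\hat z$ is a function of $(s_t,\hat z)$, and $\omega_t$ is independent of $s_t$. Data processing, the chain rule and Pinsker's inequality give, in turn,
$$I\big(s_{Ln};(y,w_{n,L})\big)\ge I(s_{Ln};\hat z)=\sum_{t=0}^{Ln-1}I\big(\omega_t;(s_t,\hat z)\big)\ge Ln\big(\tfrac12\Delta^2-o(1)\big).$$
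Comparing with (4) and letting $L\to\infty$, we get $\Delta=0$.

**Step 3: invariance.** Put $\mu_\tau=\frac1\tau\int_0^\tau(u_{-s})_*\mu\,ds$. The vanishing of $\Delta$ for every $f$ says that $\mu_1=\mu_{1/2}$. Pushing forward by elements of $A$ gives $\mu_\tau=\mu_{\tau/2}$ for every $\tau>0$. Hence $\mu_\tau=\lim_j\mu_{\tau/2^j}=\mu$. Differentiating $\tau\mu_\tau=\tau\mu$ in $\tau$ gives $(u_{-\tau})_*\mu=\mu$. ∎

## 4. The random walk has zero drift

The next proposition is the only place where the hypotheses on $\dim M$ enter.

**Proposition 3.** *For every $P$-invariant measure $\mu$ on $X$, we have $\Lambda(x)=\{0\}$ almost everywhere.*

*Proof.* By ergodic decomposition, we may assume that $\mu$ is $P$-ergodic. It projects to Haar measure by Fact 2.

If $g$ normalizes $A$ and preserves $\mu$, then
$$\Lambda(gx)=g\cdot\Lambda(x)\quad\text{almost everywhere}, \tag{5}$$
because $a^ng=g(g^{-1}ag)^n$ and $Dg^{\pm1}$ are bounded. So the function $\Lambda$ is invariant under $Z_K(A)A$.

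Every $A$-invariant $f\in L^2(\mu)$ is also $N$-invariant. This is Mautner's argument: for $u\in N$ and $a$ in the open positive chamber,
$$\|f\circ u-f\|_2=\|f\circ(a^{-n}ua^n)-f\|_2\to0.$$
Thus $\Lambda$ is $P$-invariant, hence almost everywhere constant. Note that $|\Lambda|\le d\le r(G)$.

*The measure $\mu$ is $G$-invariant.* Otherwise the Lie algebra $\mathfrak q$ of its stabilizer is proper and contains $\operatorname{Lie}(P)$. By the definition of $r(G)$, there are $r(G)$ pairwise non-proportional negative roots $\beta$ with $\mathfrak g^\beta\not\subset\mathfrak q$. By Proposition 1, $\Lambda$ contains a positive multiple of each.

So $d=r(G)$, and these multiples exhaust $\Lambda$. For $a$ in the open positive chamber, $\|Da^n\|$ then tends to $0$ almost everywhere. This is impossible, because in the case $d=r(G)$ the action preserves a continuous volume on the fibers.

*The exponents vanish.* By (5), $\Lambda$ is now invariant under the Weyl group. Suppose that $0\ne\lambda\in\Lambda$. We may take $\lambda$ dominant. Then
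$$\mathfrak g^0\oplus\bigoplus_{\langle\lambda,\beta\rangle\ge0}\mathfrak g^\beta$$
is a proper subalgebra containing $\operatorname{Lie}(P)$, where $\mathfrak g^0$ is the centralizer of $\mathfrak a$. So there are $r(G)$ pairwise non-proportional roots $\beta$ with $\langle\lambda,\beta\rangle<0$. The corresponding reflections
$$\lambda-2\frac{\langle\lambda,\beta\rangle}{\langle\beta,\beta\rangle}\,\beta$$
belong to $\Lambda$, and differ from each other and from $\lambda$. Hence $|\Lambda|\ge r(G)+1$, a contradiction. ∎

Let $G$ act on the dual bundle $F^*$ by $g\xi=\xi\circ(Dg)^{-1}$. This action is $C^1$. Fix a $K$-invariant inner product of class $C^1$ on $F^*$. For $\xi\ne0$, put
$$\phi(\xi)=\log|\xi|,\qquad \sigma(g,\xi)=\phi(g\xi)-\phi(\xi),\qquad \psi=T\phi-\phi,$$
where $T$ is the averaging operator of Fact 3.

Let $S$ be the unit sphere bundle of $F^*$. Viewed as the space of rays, it is a compact $G$-space. Both $\sigma(g,\cdot)$ and $\psi$ depend only on the ray and are continuous on $S$. We have the cocycle identity $\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi)$.

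**Corollary 4.** *The numbers $\varepsilon_n=\sup|T^n\phi-\phi|$ satisfy $\varepsilon_n=o(n)$.*

*Proof.* Let $\eta$ be a $P$-invariant measure on $S$, and put $\chi(g)=\int\sigma(g,\xi)\,d\eta(\xi)$. Then $\chi(gp)=\chi(g)+\chi(p)$ for $g\in G$ and $p\in P$.

The function $\chi$ vanishes on $K$, which preserves the norm, and on $N\subset[P,P]$. For $a\in A$, Proposition 3 applied to the projection of $\eta$ and bounded convergence give
$$\chi(a)=\int\tfrac1n\sigma(a^n,\xi)\,d\eta(\xi)\to0.$$
So $\chi=0$ on $G=KAN$. Consequently $\int\sigma(g,\cdot)\,d(m_K*\eta)=\int_K\chi(gh)\,dm_K(h)=0$ for every $g$. By Fact 2, $\psi$ has integral zero against every stationary measure on $S$.

Now take any points $\xi_n\in S$. Since $T^n\phi-\phi=\sum_{j<n}T^j\psi$, the number $\frac1n(T^n\phi-\phi)(\xi_n)$ is the integral of $\psi$ against $\frac1n\sum_{j<n}\nu^{*j}*\delta_{\xi_n}$. Every weak limit of these measures is stationary, so these numbers tend to $0$. ∎

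## 5. From zero drift to subexponential growth

Fix a finite symmetric generating set of $\Gamma$ containing the identity, with word length $|\cdot|$. Fix a smooth metric on $M$, and put
$$\mathcal D_n=\max_{|\gamma|\le n}\ \sup_{x\in M}\|D_x\alpha(\gamma)\|.$$

**Proposition 5.** $\mathcal D_n=e^{o(n)}$.

*Proof.* Every diffeomorphism of $M$ preserves Liouville measure on $T^*M$, whether or not it preserves a volume on $M$. So Haar measure times Liouville measure defines a $G$-invariant measure $m$ on $F^*=(G\times T^*M)/\Gamma$. In polar coordinates,
$$dm=r^{d-1}\,dr\,dm_S,$$
where $m_S$ has a positive continuous density on $S$. Let $B=\{|\xi|\le1\}$. We apply Fact 3 to $L^2(F^*,m)$.

**Step 1: invariant sets of moderate measure almost cover $B$.** The function $\Theta(t)=\log(1+e^{-dt})$ is convex and decreasing, and
$$f=\Theta\circ\phi=\log(1+|\xi|^{-d})$$
belongs to $L^2(m)$. By Jensen's inequality, on $B$ we have
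$$T^nf\ge\Theta(T^n\phi)\ge\Theta(\varepsilon_n)=:2c_n.$$
Corollary 4 gives $c_n^{-1}=e^{o(n)}$.

The set $E_n=\{\Pi f>c_n\}$ is $G$-invariant modulo null sets. On $B\setminus E_n$ we have $T^nf-\Pi f\ge c_n$. Chebyshev's inequality gives
$$m(E_n)\le c_n^{-2}\|f\|_2^2,\qquad m(B\setminus E_n)\le\rho^{2n}c_n^{-2}\|f\|_2^2. \tag{6}$$

**Step 2: on such sets, $\sigma$ is a coboundary with small tails.** Let $E$ be any invariant set of finite measure. We work in the invariant subspace $L^2(E)$, which contains the restriction of the bounded function $\psi$.

The vector $j\,\Pi\psi=\Pi(T^j\phi-\phi)$ has norm at most $\varepsilon_jm(E)^{1/2}=o(j)$. So $\Pi\psi=0$. By Fact 3, the series
$$\zeta=\sum_{j\ge0}T^j\psi$$
converges in $L^2(E)$. It satisfies $\zeta-T\zeta=\psi$ and
$$\|\zeta-(T^n\phi-\phi)\|_{L^2(E)}\le\frac{\rho^n}{1-\rho}\,\|\psi\|_\infty\,m(E)^{1/2}.$$
Hence, with $C$ independent of $E$ and $n$,
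$$m\{\xi\in E:|\zeta(\xi)|>\varepsilon_n+1\}\le C\rho^{2n}m(E). \tag{7}$$

We claim that $\bar\phi=\phi+\zeta$ is invariant on $E$. The function
$$J(g,\xi)=\bar\phi(g\xi)-\bar\phi(\xi)=\sigma(g,\xi)+\zeta(g\xi)-\zeta(\xi)$$
is integrable for $\nu\otimes m|_E$, and $\int J\,d\nu=\psi+T\zeta-\zeta=0$. The involution $(g,\xi)\mapsto(g^{-1},g\xi)$ preserves $\nu\otimes m|_E$ and changes the sign of $J$. Therefore
$$\iint J(g,\xi)\big(\arctan\bar\phi(g\xi)-\arctan\bar\phi(\xi)\big)=-2\iint J(g,\xi)\arctan\bar\phi(\xi)=0.$$
The integrand on the left is positive wherever $J\ne0$. So for $\nu$-almost every $g$, we have $\bar\phi\circ g=\bar\phi$ almost everywhere on $E$. These $g$ form a subgroup of full $\nu$-measure, which must be all of $G$. Thus, for **every** $g\in G$,
$$\sigma(g,\xi)=\zeta(\xi)-\zeta(g\xi)\quad\text{for almost every }\xi\in E. \tag{8}$$

Take $E=E_n$. Since $g$ preserves $m|_E$, (6)–(8) give
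$$m\{\xi\in B:|\sigma(g,\xi)|>2\varepsilon_n+2\}\le(2C+1)\,\rho^{2n}c_n^{-2}\|f\|_2^2.$$
The right side is $\rho^{2n}e^{o(n)}$ and does not depend on $g$. So there is $n_0$ such that
$$m_S\{|\sigma(g,\cdot)|>2\varepsilon_n+2\}\le\rho^n\qquad\text{for all }g\in G,\ n\ge n_0. \tag{9}$$

**Step 3: from most points to all points.** Each generator $\gamma$ of $\Gamma$ acts on $S$ by a $C^1$ map, and $\sigma(\gamma,\cdot)$ is $C^1$. By the cocycle identity, there is $C_1$ such that $\sigma(\gamma,\cdot)$ is $e^{C_1\ell}$-Lipschitz whenever $|\gamma|\le\ell$ and $\ell\ge1$.

So $|\sigma(\gamma,\cdot)|$ is within $1$ of its maximum on a ball of $m_S$-measure at least $e^{-C_2\ell}$, for a constant $C_2$. Fix an integer $R\ge n_0$ with $\rho^R<e^{-C_2}$. For $n=R\ell$, this ball is too large to lie in the set in (9). Hence
$$\max_S|\sigma(\gamma,\cdot)|\le2\varepsilon_{R\ell}+3=o(\ell).$$
Restricting to the fiber over the identity coset proves the proposition. ∎

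## 6. The invariant metric

We now work with the action of $\Gamma$ on $T^*M$ and its Liouville measure. Let $T$, $\Pi$ and $\rho$ be given by Fact 3 for this action. Let $q(\xi)=|\xi|^2$ be the smooth background metric on $T^*M$, and let $B=\{q\le1\}$. Put
$$q_n=T^nq.$$
Each $q_n$ is quadratic on the fibers, so it is a section of $\operatorname{Sym}^2TM$. It satisfies
$$q_n\ge\mathcal D_n^{-2}q. \tag{10}$$

**Step 1: exponential decay in $L^2$.** Let $f_n=q\cdot\mathbf 1_{\{|\xi|\le\mathcal D_{n+1}\}}$. By Proposition 5,
$$\|f_n\|_2=C\,\mathcal D_{n+1}^{2+d/2}=e^{o(n)}.$$
Words of length at most $n+1$ send $B$ into the region where $f_n=q$. So for each generator $\gamma$,
$$q_n\circ\gamma-q_n=(T^nf_n)\circ\gamma-T^nf_n\quad\text{on }B.$$
Since $\Pi f_n$ is invariant, Fact 3 gives
$$\|q_n\circ\gamma-q_n\|_{L^2(B)}\le2\rho^n\|f_n\|_2=\rho^ne^{o(n)}. \tag{11}$$
On fiberwise quadratic functions, the $L^2(B)$ norm is equivalent to the $L^2$ norm of sections over $M$.

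**Step 2: subexponential growth of higher norms.** Let $\|\cdot\|_s$ be the $C^s$ norm of sections in a fixed finite atlas, and put
$$Q_s(n)=\max_{|\gamma|\le n}\|q\circ\gamma\|_s.$$
We claim that $Q_s(n)=e^{o(n)}$ for every finite $s\in[0,k-1]$. For $s=0$ this follows from Proposition 5.

For $s>0$, let $s^-$ be the largest integer strictly less than $s$. For any $C^s$ section $p$ and $|\gamma|\le\ell$, the chain and product rules give
$$\|p\circ\gamma\|_s\le C_s\mathcal D_\ell^{s+2}\|p\|_s+C_{s,\ell}\|p\|_{s^-},$$
with $C_s\ge1$ independent of $\ell$. Indeed, the terms in which all derivatives fall on $p$, including the Hölder quotient if $s$ is not an integer, involve only first derivatives of $\alpha(\gamma)^{\pm1}$. All other terms are controlled by $\|p\|_{s^-}$. Thus
$$Q_s(n+\ell)\le C_s\mathcal D_\ell^{s+2}Q_s(n)+C_{s,\ell}Q_{s^-}(n).$$
By induction $Q_{s^-}(n)=e^{o(n)}$, so
$$\limsup_n\tfrac1n\log Q_s(n)\le\tfrac1\ell\log\big(C_s\mathcal D_\ell^{s+2}\big).$$
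Letting $\ell\to\infty$ proves the claim. In particular, for each generator $\gamma$,
$$\|q_n\circ\gamma-q_n\|_s\le2Q_s(n+1)=e^{o(n)}. \tag{12}$$

**Step 3: convergence and positivity.** By (11), (12) and Fact 5, the sections $q_n\circ\gamma-q_n$ tend to zero exponentially fast in $C^s$ for every $s<k-1$. Their average over the generators is $q_{n+1}-q_n$. So $q_n$ converges exponentially fast in each such $C^s$ to a $\Gamma$-invariant section $q_\infty$.

By (10) and exponential convergence in $C^0$, there are $C,c>0$ such that
$$q_\infty\ge\big(\mathcal D_n^{-2}-Ce^{-cn}\big)\,q\qquad\text{for all }n.$$
By Proposition 5, the coefficient is positive for large $n$. So $q_\infty$ is positive definite everywhere. Its dual is an $\alpha(\Gamma)$-invariant Riemannian metric on $M$, of class $C^{k-1-\delta}$ for all $\delta>0$. This proves the Theorem. ∎

**Remark.** The last paragraph of the proof of Corollary 4 and §§5–6 use no structure theory. They apply verbatim with $G=\Gamma$ any discrete Kazhdan group, $X=M$, and $\nu$ uniform on a finite symmetric generating set containing the identity. This gives a criterion valid in every dimension. *If such a group acts on a closed manifold by $C^k$ diffeomorphisms, $k\ge2$, and $\iint\sigma\,d\nu\,d\eta=0$ for every stationary measure $\eta$ on the cosphere bundle, then it preserves a Riemannian metric that is $C^{k-1-\delta}$ for all $\delta>0$.*
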